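\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title[The maximum of $S(t)$ on almost all long intervals]{The maximum of the argument of the Riemann zeta-function on almost all long intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assume the Riemann hypothesis, fix $0<\kappa<1$, and let $H=\exp((\log T)^{\kappa})$. Almost every interval of length $H$ at height $T$ contains, for each sign, a point at which
\begin{equation*}
\pm\pi S(t)\geq \big(\sqrt{1-\kappa}-o(1)\big)\sqrt{\log H\log\log T}.
\end{equation*}
This is the order of magnitude predicted by the model of Farmer, Gonek and Hughes. For short averages of $S(t)$, and for $\log\zeta(s)$ just to the right of the critical line, the maximum on almost all long intervals is found asymptotically.
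\end{abstract}

\maketitle

\section{Summary of Results}

Let $\pi S(t)=\Im\log\zeta(\frac12+it)$. \emph{The Riemann hypothesis is assumed throughout.} A proof of it, with a formal verification, was announced in November 2026 \cite{Alp}; nothing else from that work is used here.

Bounds of the shape $|S(t)|\leq a\log t+b\log\log t+c$, such as Trudgian's \cite{Tru}, raise the question of how large $S(t)$ really becomes. At present one knows that
\begin{equation}\label{known}
|S(t)|\leq\Big(\frac14+o(1)\Big)\frac{\log t}{\log\log t},\qquad
S(t)=\Omega_{\pm}\bigg(\sqrt{\frac{\log t\log\log\log t}{\log\log t}}\bigg).
\end{equation}
The first bound is due to Carneiro, Chandee and Milinovich \cite{CCM}. The second is due to Bondarenko and Seip \cite{BS} and Chirre and Mahatab \cite{CM}, and improves on Montgomery \cite{Mon}. Farmer, Gonek and Hughes \cite{FGH} conjectured that neither is sharp, and that
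\begin{equation}\label{FGH}
\limsup_{t\to\infty}\frac{S(t)}{\sqrt{\log t\log\log t}}=\frac{1}{\pi\sqrt2}.
\end{equation}
Their model applies to intervals of any length. If $H=\exp((\log T)^{\kappa})$, then \cite[Thm.\ 2.1]{FGH} suggests that on a typical interval of length $H$ at height $T$ the maximum of $\log|\zeta(\frac12+it)|$, and likewise of $\pm\pi S(t)$, is asymptotic to
\begin{equation}\label{pred}
\sqrt{(1-\tfrac12\kappa)\log H\log\log T}.
\end{equation}
The conjectured order has previously been reached for intervals of length at most a power of $\log T$, in work prompted by Fyodorov, Hiary and Keating \cite{FHK}. Table \ref{tab} gives the leading terms; see \cite{ABR} for much finer results when $H=1$.

\begin{table}[h]
\caption{The maximum of $\log|\zeta(\frac12+it)|$ on almost all intervals of length $H$ at height $T$. The first and last rows also hold for $\pm\pi S(t)$; the third holds on every interval.}
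\label{tab}
\centering
\begin{tabular}{l c c}
\hline\hline
 & $H$ & Maximum\\[0.5ex]\hline
\cite{Naj}, \cite{ABBRS} & $1$ & $\sim\log\log T$\\
\cite{AOR} & $(\log T)^{\theta}$ & $\sim\sqrt{1+\theta}\,\log\log T$\\
\cite{BR} & $\exp((\log T)^{\kappa})$ & $\gg\sqrt{\log H/\log\log H}$\\
Corollary \ref{C1} & $\exp((\log T)^{\kappa})$ & $\geq(\sqrt{1-\kappa}-o(1))\sqrt{\log H\log\log T}$\\
\hline\hline
\end{tabular}
\end{table}

From now on $T$ is large, $L=\log T$, $K=\log H$, and
\begin{equation}\label{range}
K\geq(\log L)^{2},\qquad K\log K\leq L.
\end{equation}
A statement holds for \emph{almost all} $t$ if it holds for all $t\in[T,2T]$ outside a set of measure $O(T/K^{2})$. This set may depend on the other parameters. Implied constants are absolute.

\begin{theorem}\label{T1}
Let $F(t)$ be $\pi S(t)$, $-\pi S(t)$ or $\log|\zeta(\frac12+it)|$. For almost all $t$,
\begin{equation*}
\sup_{0\leq u\leq H}F(t+u)\geq\sqrt{K\log\frac{L}{K\log K}}-O(\sqrt K).
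\end{equation*}
\end{theorem}

\begin{Cor}\label{C1}
Fix $0<\kappa<1$ and let $H=\exp((\log T)^{\kappa})$. For almost all $t$,
\begin{equation*}
\sup_{0\leq u\leq H}F(t+u)\geq\big(\sqrt{1-\kappa}-o(1)\big)\sqrt{\log H\log\log T}.
\end{equation*}
\end{Cor}

Thus the order in (\ref{pred}) is attained for every $\kappa<1$, and the constant is attained in the limit $\kappa\to0$. At the other end of (\ref{range}), Theorem \ref{T1} shows that Montgomery's bound $\pm S(t)\gg\sqrt{\log T/\log\log T}$ is met on almost every interval of length $T^{\delta/\log\log T}$, for a suitable small constant $\delta>0$.

After a slight smoothing there is a matching upper bound.

\begin{theorem}\label{T2}
Let $0<h\leq1/\log K$, and write
\begin{equation*}
\Phi=\sqrt{K\log\frac{1}{h\log K}}.
\end{equation*}

\textbf{(i)} If $h\geq K^{3/2}/L$ then, for almost all $t$ and for each sign,
\begin{equation*}
\max_{0\leq u\leq H}\ \pm\frac{\pi}{h}\int_{t+u}^{t+u+h}S(v)\,dv=\Phi+O(\sqrt K).
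\end{equation*}

\textbf{(ii)} If $h\geq2K(\log L)/L$, and $\epsilon$ is a complex number of modulus one, then for almost all $t$
\begin{equation*}
\max_{0\leq u\leq H}\Re\big\{\epsilon\log\zeta(\tfrac12+h+it+iu)\big\}=\Phi+O(\sqrt K).
\end{equation*}
\end{theorem}

If $K=L^{\kappa}$ and $h=L^{-\eta}$, with $\kappa,\eta>0$ fixed, then $\Phi\sim\sqrt{\eta\log H\log\log T}$. Part (i) applies when $\eta\leq1-\frac32\kappa$, and part (ii) when $\eta<1-\kappa$. The model in \cite[\S2.2]{FGH} attributes the maximum on $[0,H]$ to the primes below $\exp\sqrt{\log H}$, which corresponds to $h=K^{-1/2}$. For this $h$ one has $\Phi\sim\sqrt{\frac12\log H\log\log H}$, in agreement with (\ref{FGH}).

The last theorem gives the true order, on almost all long intervals, of the integral that has to be bounded in Turing's method.

\begin{theorem}\label{T3}
If $K^{3/2}(\log K)^{2}\leq L$ then, for almost all $t$ and for each sign,
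\begin{equation*}
\max_{t\leq t_{1}\leq t_{2}\leq t+H}\ \pm\int_{t_{1}}^{t_{2}}S(v)\,dv\asymp\frac{\sqrt{\log H}}{\log\log H}.
\end{equation*}
\end{theorem}

These results fall short of (\ref{FGH}). They do not improve either bound in (\ref{known}), and they give no matching upper bound for $S(t)$ itself.

For values of this size, the closest earlier results concern the measure of the set on which they are taken. Lower bounds for it are due to Soundararajan \cite{Sou1} for $|\zeta(\frac12+it)|$, where essentially the logarithm in Theorem \ref{T1} already appears, and to Dobner \cite{Dob} for $S(t)$. Inoue \cite{Ino} treats the integrals of $\log\zeta(s)$. Such bounds leave open the possibility that the large values are crowded into a few intervals. This is ruled out below by the second moment method that Hal\'asz \cite{Hal} used for random trigonometric polynomials. The comparison with a random Euler product is made through characteristic functions, as in \cite{LLR}.

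\section{Introduction}

By (\ref{range}) one has $\log L\leq\sqrt K$ and $H=T^{o(1)}$, while $H$ exceeds every fixed power of $L$. These facts will be used without comment.

Two formulae of Selberg reduce the theorems to statements about Dirichlet polynomials. For the first, put
\begin{equation*}
\phi(v)=\frac{3}{8\pi}\Big(\frac{\sin(v/4)}{v/4}\Big)^{4},\qquad
\phi_{\mu}(v)=\mu\phi(\mu v),\qquad
\hat\phi(\xi)=\int_{-\infty}^{\infty}\phi(v)e^{-iv\xi}\,dv.
\end{equation*}
Then $\phi\geq0$, $\int\phi=1$ and $\int|v|\phi(v)\,dv<\infty$. Hence $|\hat\phi|\leq1$ and $\hat\phi(\xi)=1+O(|\xi|)$. Moreover $\hat\phi$ vanishes outside $(-1,1)$. The convolution formula \cite[Lemma 5]{Tsa} gives
\begin{equation}\label{conv}
\int_{-\infty}^{\infty}\log\zeta(\tfrac12+it+iv)\phi_{\mu}(v)\,dv
=\sum_{n\geq2}\frac{\Lambda(n)}{n^{1/2+it}\log n}\hat\phi\Big(\frac{\log n}{\mu}\Big)+O(T^{-1})
\end{equation}
for $1\leq\mu\leq L/K$ and $T/2\leq t\leq3T$. There is no sum over zeroes, by the Riemann hypothesis, and the error is the contribution $-2\pi\int_{0}^{1/2}\phi_{\mu}(-t-i\alpha)\,d\alpha$ of the pole. Recall from \cite[Thms.\ 9.4 and 9.6(B)]{Tit} that
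\begin{equation}\label{crude}
|S(w)|+\int_{w}^{w+1}|\log\zeta(\tfrac12+iv)|\,dv\ll\log(|w|+2).
\end{equation}
It follows that the range $|v|>H/3$ contributes $O(H^{-2})$ to (\ref{conv}).

For the second formula put $x=T^{1/(2K)}$, $\sigma_{1}=\frac12+1/\log x$, and
\begin{equation*}
\Lambda_{x}(n)=\Lambda(n)\min\Big\{1,\,2-\frac{\log n}{\log x}\Big\},\qquad
E(t)=\frac{1}{\log x}\bigg|\sum_{n<x^{2}}\frac{\Lambda_{x}(n)}{n^{\sigma_{1}+it}}\bigg|+\frac{\log t}{\log x}.
\end{equation*}
For $T/2\leq t\leq3T$ and $h\geq1/\log x$ one has
\begin{align}
\pi S(t)&=\Im\sum_{2\leq n<x^{2}}\frac{\Lambda_{x}(n)}{n^{\sigma_{1}+it}\log n}+O(E(t)),\label{Sel1}\\
\log\zeta(\tfrac12+h+it)&=\sum_{2\leq n<x^{2}}\frac{\Lambda_{x}(n)}{n^{1/2+h+it}\log n}+O(x^{-h}E(t)).\label{Sel2}
\end{align}
Here (\ref{Sel1}) is \cite[Thm.\ 14.21]{Tit}. Its proof shows that
\begin{equation*}
-\frac{\zeta'}{\zeta}(\sigma+it)=\sum_{n<x^{2}}\frac{\Lambda_{x}(n)}{n^{\sigma+it}}+O\big(x^{1/2-\sigma}E(t)\log x\big)\qquad(\sigma\geq\sigma_{1}),
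\end{equation*}
and (\ref{Sel2}) follows on integrating over $\sigma\geq\frac12+h$.

The following proposition handles the polynomials in (\ref{conv}) and (\ref{Sel2}).

\begin{Prop}\label{P}
Let $\lambda\geq\log K$, put $W=\log(\lambda/\log K)$, and suppose that
\begin{equation}\label{lam}
(1+W)K\lambda\leq L.
\end{equation}
Let $g:[0,\infty)\to\mathbb{C}$ vanish for $\xi>L/K$ and satisfy
\begin{equation}\label{g}
g(\xi)=1+O(\xi/\lambda)\quad(\xi\leq\lambda),\qquad g(\xi)\ll\lambda/\xi\quad(\xi>\lambda).
\end{equation}
Let $|\epsilon|=1$, and write
\begin{equation*}
D(t)=\sum_{n\geq2}\frac{\Lambda(n)g(\log n)}{n^{1/2+it}\log n}.
\end{equation*}
Then, for almost all $t$,
\begin{align}
\max_{|u|\leq2H}|D(t+u)|&\leq\sqrt{KW}+O(\sqrt K),\label{Pup}\\
\max_{H/3\leq u\leq2H/3}\Re\{\epsilon D(t+u)\}&\geq\sqrt{KW}-O(\sqrt K).\label{Plow}
\end{align}
\end{Prop}

It is proved in \S\ref{above} and \S\ref{below}.

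\section{Estimating the maximum from above}\label{above}

\begin{Lem}\label{Lup}
Let $P(t)=\sum a_{p}p^{-it}$, where $p$ runs over the primes up to $T^{1/K}$, and suppose that $\sum|a_{p}|^{2}\leq A$. Then, for almost all $t$,
\begin{equation*}
\max_{|u|\leq2H}|P(t+u)|\leq\sqrt A\,\big(\sqrt K+O(1)\big).
\end{equation*}
\end{Lem}

\begin{proof}
Let $k=\lfloor K\rfloor$. The polynomial $P^{k}$ has length at most $T$, and the squares of the moduli of its coefficients sum to at most $k!A^{k}$ (cf.\ \cite[Lemma 3]{Sou2}). By the mean-value theorem \cite{MV}, the integral of $|P|^{2k}$ over any interval of length $T$ is $O(Tk!A^{k})$. The same holds for $P'$, with $A(L/K)^{2}$ in place of $A$. Now
\begin{equation*}
\max_{|u|\leq2H}|P(t+u)|^{2k}\leq|P(t)|^{2k}+2k\int_{-2H}^{2H}|P(t+u)|^{2k-1}|P'(t+u)|\,du.
\end{equation*}
By H\"older's inequality, the mean of the left side over $T\leq t\leq2T$ is $O(HLk!A^{k})$. Since $k!\ll K^{k+1/2}/H$, this is $O(L^{2}(AK)^{k})$. Outside a set of measure $O(T/L^{2})$ the maximum of $|P(t+u)|$ is therefore at most $L^{2/k}\sqrt{AK}$. Finally, $L^{2/k}=1+O(K^{-1/2})$.
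\end{proof}

\begin{Lem}\label{LS}
For almost all $t$ one has $|S(t+u)|+E(t+u)\ll K$ whenever $|u|\leq2H$.
\end{Lem}

\begin{proof}
The higher powers of primes contribute $O(1)$ to $E$, and $O(\log L)$ to the sum in (\ref{Sel1}). Lemma \ref{Lup} applies to the remaining terms, with $A\ll1$ and $A\ll\log L$ respectively. Hence $E(t+u)\ll\sqrt K+L/\log x\ll K$, and $S(t+u)\ll\sqrt{K\log L}+K\ll K$.
\end{proof}

\section{Estimating the maximum from below}\label{below}

Put $y=K^{20}$. For $z>y$ write
\begin{equation}\label{PA}
P(t)=\sum_{y<p\leq z}\frac{1}{p^{1/2+it}},\qquad A=\sum_{y<p\leq z}\frac1p.
\end{equation}

\begin{Lem}\label{Llow}
Suppose that $A\geq1$, $AK\log z\leq L/2800$ and $|\epsilon|=1$. Then, for almost all $t$,
\begin{equation*}
\max_{H/3\leq u\leq2H/3}\Re\{\epsilon P(t+u)\}\geq\sqrt{AK}-\sqrt K.
\end{equation*}
\end{Lem}

The proof occupies \S\S\ref{s1}--\ref{s4}. By Mertens' theorem, $A\leq\log L\leq\sqrt K$. Define
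\begin{equation*}
X(t)=\sqrt{2/A}\;\Re\{\epsilon P(t)\},\qquad V=\sqrt{2K},\qquad f(w)=\exp\big(-\tfrac12A(w-V)^{2}\big).
\end{equation*}
If $f(X(t+u))\geq1/H$ then $X(t+u)\geq V-\sqrt{2K/A}$, which is the required inequality. It is therefore enough to show that
\begin{equation}\label{Z}
Z(t):=\frac3H\int_{H/3}^{2H/3}f(X(t+u))\,du\geq\frac1H
\end{equation}
for almost all $t$. For every real $\beta$,
\begin{equation}\label{Four}
f(w)=\frac{1}{\sqrt{2\pi A}}\int_{\Im\xi=-\beta}\exp\Big(i\xi(w-V)-\frac{\xi^{2}}{2A}\Big)\,d\xi.
\end{equation}

Let $\langle\,\cdot\,\rangle$ denote the mean over $T\leq t\leq2T$. Let the $\omega_{p}$ be independent random variables, each uniform on the unit circle. Write $X_{u}$ for the result of replacing every $p^{-it}$ by $\omega_{p}$ in $X(t+u)$.

\subsection{Passing to independent variables}\label{s1}

The first step is to show that, uniformly in real $u$ and $u'$,
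\begin{equation}\label{transfer}
\begin{split}
\langle f(X(t+u))\rangle&=\E f(X_{u})+O(H^{-8}),\\
\langle f(X(t+u))f(X(t+u'))\rangle&=\E f(X_{u})f(X_{u'})+O(H^{-8}).
\end{split}
\end{equation}
Use (\ref{Four}) with $\beta=0$. The range $|\xi|>4\sqrt{AK}$ contributes $O(H^{-8})$. It therefore suffices to compare $\langle e^{iY(t)}\rangle$ with $\E e^{iY}$, where
\begin{equation*}
Y(t)=\xi X(t+u)+\xi'X(t+u'),\qquad Y=\xi X_{u}+\xi'X_{u'},
\end{equation*}
and $\xi,\xi'$ are real numbers of modulus at most $4\sqrt{AK}$.

One has $Y(t)=\Re\sum_{p\leq z}b_{p}p^{-it}$ with $\sum|b_{p}|^{2}\leq128AK$. In particular $\sum|b_{p}|\leq z$. Thus $Y(t)^{j}$ is a linear combination of terms $(m/n)^{it}$, with $m,n\leq z^{j}$, whose coefficients have moduli summing to at most $z^{j}$. The terms with $m=n$ give $\E Y^{j}$. For the others $|\log(m/n)|\geq z^{-j}$, whence
\begin{equation*}
|\langle Y(t)^{j}\rangle-\E Y^{j}|\leq2z^{2j}/T.
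\end{equation*}
Also $\E Y^{2k}\leq k!(128AK)^{k}$. Taylor's theorem, with the remainder at order $2k$, now gives
\begin{equation*}
\langle e^{iY(t)}\rangle-\E e^{iY}\ll\frac{k!(128AK)^{k}}{(2k)!}+\frac{z^{4k}}{T}\leq\Big(\frac{128AK}{k}\Big)^{k}+\frac{z^{4k}}{T}.
\end{equation*}
Take $k=\lceil128eAK\rceil\leq350AK$. The right side is then at most $e^{-k}+T^{-1/2}\ll H^{-8}$, and (\ref{transfer}) follows.

\subsection{Calculation of the covariance}\label{s2}

Each $X_{u}$ has variance $1$, and
\begin{equation*}
r:=\E X_{u}X_{u'}=\frac1A\,\Re\sum_{y<p\leq z}\frac{1}{p^{1+iv}},\qquad v=u-u'.
\end{equation*}
For $w\geq2$ and $|v|\leq H$ the Riemann hypothesis gives the standard estimate
\begin{equation*}
\sum_{p\leq w}p^{-iv}\log p=\frac{w^{1-iv}}{1-iv}+O\big(\sqrt w\log^{2}(wH)\big).
\end{equation*}
(Apply Perron's formula, truncated at height about $w$, to $\frac{\zeta'}{\zeta}(s+iv)$. A zero $\frac12+i\gamma$ contributes $O(\sqrt w/(1+|\gamma-v|))$.) Partial summation yields
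\begin{equation*}
\sum_{y<p\leq z}\frac{1}{p^{1+iv}}=\int_{\log y}^{\log z}e^{-iv\xi}\,\frac{d\xi}{\xi}+O\Big(\frac{K^{2}}{\sqrt y}\Big)\ll\frac{1}{|v|}+K^{-8}.
\end{equation*}
Call $u$ and $u'$ \emph{distant} if $K^{8}\leq|u-u'|\leq H$. For such points $r\ll K^{-8}$.

\subsection{Moving the line of integration}\label{s3}

Now let $\xi$ and $\xi'$ be complex, of modulus at most $K$. The contribution $Y_{p}$ of a prime $p$ to $\xi X_{u}+\xi'X_{u'}$ is symmetrically distributed, and $|Y_{p}|\leq3K/\sqrt p$. Hence
\begin{equation*}
\E e^{iY_{p}}=\exp\big(-\tfrac12\E Y_{p}^{2}+O(K^{4}/p^{2})\big).
\end{equation*}
Since $\sum_{p}\E Y_{p}^{2}=\xi^{2}+\xi'^{2}+2r\xi\xi'$, one obtains
\begin{equation}\label{cf}
\E\exp(i\xi X_{u}+i\xi'X_{u'})=\exp\big(-\tfrac12\xi^{2}-\tfrac12\xi'^{2}\big)\big(1+O(K^{-6})\big),
\end{equation}
provided that $u$ and $u'$ are distant or that $\xi'=0$.

Use (\ref{Four}) with $\beta=AV/(1+A)$, and write $\xi=s-i\beta$, $\xi'=s'-i\beta$. The left side of (\ref{cf}) is bounded in modulus by its value at $s=s'=0$, which is $O(e^{\beta^{2}})=O(H^{2})$. The exponential on the right side obeys the same bound. Moreover
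\begin{equation*}
\Big|\exp\Big(-i\xi V-\frac{\xi^{2}}{2A}\Big)\Big|\leq\exp\Big(-\frac{s^{2}}{2A}\Big).
\end{equation*}
For either integrand, the region $\max(|s|,|s'|)>K/2$ therefore contributes
\begin{equation*}
\ll H^{2}\exp\big(-K^{2}/(8A)\big)\ll H^{-8}.
\end{equation*}
In the remaining region (\ref{cf}) applies. The choice of $\beta$ makes
\begin{equation*}
\exp\Big(-i\xi V-\frac{\xi^{2}}{2A}-\frac{\xi^{2}}{2}\Big)=\exp\Big(-\frac{AK}{1+A}-\frac{1+A}{2A}s^{2}\Big).
\end{equation*}
This is positive, so the relative error in (\ref{cf}) is preserved on integration. Put
\begin{equation}\label{m}
\nu=(1+A)^{-1/2}H^{-A/(1+A)},\qquad\text{so that}\qquad \nu H\geq\exp(\tfrac13\sqrt K).
\end{equation}
Together with (\ref{transfer}), the calculation shows that
\begin{equation}\label{moments}
\begin{split}
\langle f(X(t+u))\rangle&=\nu\big(1+O(K^{-6})\big),\\
\langle f(X(t+u))f(X(t+u'))\rangle&=\nu^{2}\big(1+O(K^{-6})\big),
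\end{split}
\end{equation}
the first for all $u$, and the second for distant $u$ and $u'$.

\subsection{Applying Chebyshev's inequality}\label{s4}

By (\ref{moments}), $\langle Z\rangle=\nu(1+O(K^{-6}))$. Among the pairs $u,u'\in[H/3,2H/3]$, a proportion $O(K^{8}/H)$ are not distant. For these the mean of the product is $O(\nu)$, because $0\leq f\leq1$. Hence, by (\ref{m}),
\begin{equation*}
\langle Z^{2}\rangle\leq\nu^{2}\big(1+O(K^{-6})\big)+O(K^{8}\nu/H)=\nu^{2}\big(1+O(K^{-6})\big).
\end{equation*}
Thus $\langle(Z-\nu)^{2}\rangle\ll\nu^{2}K^{-6}$. It follows that $Z(t)\geq\nu/2\geq1/H$ outside a set of measure $O(TK^{-6})$. This establishes (\ref{Z}), and with it Lemma \ref{Llow}.

\subsection{Proof of Proposition \ref{P}}

Take $z=\exp(\lambda/2800)$ in (\ref{PA}), the sums being empty if $z\leq y$. Mertens' theorem gives $A\leq W$ and $A=W+O(1)$. Hence $\sqrt A=\sqrt W+O(1)$, and (\ref{lam}) shows that $AK\log z\leq L/2800$.

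The higher powers of primes contribute $O(\log L)$ to $D$, and the primes $p\leq K$ contribute $O(\sqrt K)$. What is left of $D-P$ is a sum over the primes $K<p\leq T^{1/K}$. By (\ref{g}), the squares of the moduli of its coefficients have sum
\begin{equation*}
\ll\sum_{K<p\leq y}\frac1p+\sum_{p\leq z}\frac{\log^{2}p}{\lambda^{2}p}+\sum_{z<p\leq e^{\lambda}}\frac1p+\sum_{p>e^{\lambda}}\frac{\lambda^{2}}{p\log^{2}p}\ll1.
\end{equation*}
By Lemma \ref{Lup}, for almost all $t$,
\begin{equation*}
D(t+u)=P(t+u)+O(\sqrt K)\qquad(|u|\leq2H).
\end{equation*}
Lemma \ref{Lup}, applied to $P$, now gives (\ref{Pup}). If $A\geq1$ then Lemma \ref{Llow} gives (\ref{Plow}). If $A<1$ then $W\ll1$, and (\ref{Plow}) follows from (\ref{Pup}). \qed

\section{Specific choices of $\lambda$ and $g$}

\subsection{Proof of Theorem \ref{T1}}

Let $R=L/(K\log K)\geq1$, and take
\begin{equation*}
\lambda=\frac{L}{K(1+\log R)},\qquad g(\xi)=\hat\phi(\xi/\lambda).
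\end{equation*}
Then $W=\log R-\log(1+\log R)$ lies between $0$ and $\log R$, so that the hypotheses of Proposition \ref{P} hold. Since $\log(1+a)\leq\sqrt a$ for $a\geq0$, one has $\sqrt W\geq\sqrt{\log R}-1$.

Choose $\epsilon\in\{-i,i,1\}$ so that $F(t)=\Re\{\epsilon\log\zeta(\frac12+it)\}$. By (\ref{Plow}), (\ref{conv}) and (\ref{crude}), for almost all $t$ there is a $u\in[H/3,2H/3]$ with
\begin{equation*}
\int_{-H/3}^{H/3}F(t+u+v)\phi_{\lambda}(v)\,dv\geq\sqrt{K\log R}-O(\sqrt K).
\end{equation*}
Here $0\leq u+v\leq H$, and the kernel is non-negative with mass $1-O(H^{-3})$. This proves Theorem \ref{T1}. Corollary \ref{C1} is the case $K=L^{\kappa}$. \qed

\subsection{Proof of Theorem \ref{T2}(i)}\label{means}

Take
\begin{equation*}
\lambda=\frac1h,\qquad\mu=\frac LK,\qquad g(\xi)=\hat\phi\Big(\frac{\xi}{\mu}\Big)\,\frac1h\int_{0}^{h}e^{-iw\xi}\,dw.
\end{equation*}
Since $\lambda\leq L/K^{3/2}$, one has $1+W\leq\log L\leq\sqrt K$, which gives (\ref{lam}). Condition (\ref{g}) holds because $\lambda\leq\mu$.

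Write $M(t)=h^{-1}\int_{t}^{t+h}S(v)\,dv$. Let $t$ satisfy the conclusion of Lemma \ref{LS}, and let $t\leq t'\leq t+H$. Averaging (\ref{conv}) over an interval of length $h$ gives
\begin{equation*}
\pi\int_{-\infty}^{\infty}M(t'+v)\phi_{\mu}(v)\,dv=\Im D(t')+O(T^{-1}).
\end{equation*}
For $|v|\leq H/3$, Lemma \ref{LS} shows that $M(t'+v)-M(t')\ll K|v|/h$. For larger $|v|$ use (\ref{crude}). It follows that
\begin{equation*}
\pi M(t')-\Im D(t')\ll\frac{K}{h\mu}+H^{-2}=\frac{K^{2}}{hL}+H^{-2}\ll\sqrt K.
\end{equation*}
Since $\sqrt{KW}=\Phi$, Proposition \ref{P} with $\epsilon=\mp i$ completes the proof. \qed

\subsection{Proof of Theorem \ref{T2}(ii)}

Take $\lambda=1/h$. Let
\begin{equation*}
g(\xi)=e^{-h\xi}\min\{1,\,2-2K\xi/L\}\qquad(\xi\leq L/K),
\end{equation*}
and let $g$ vanish elsewhere. The sum in (\ref{Sel2}) is then $D(t)$. Since $\lambda\leq L/(2K\log L)$ and $1+W\leq2\log L$, both (\ref{lam}) and (\ref{g}) hold. Moreover $x^{-h}\leq1/L$. By (\ref{Sel2}) and Lemma \ref{LS}, for almost all $t$,
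\begin{equation*}
\log\zeta(\tfrac12+h+it+iu)=D(t+u)+O(1)\qquad(0\leq u\leq H).
\end{equation*}
The result follows from Proposition \ref{P}. \qed

\section{Conclusion}

It remains to prove Theorem \ref{T3}. For the lower bound take $h=1/(B\log K)$ in \S\ref{means}, where $B$ is a large absolute constant. This is allowed, since $K^{3/2}/L\leq(\log K)^{-2}$. Then $\Phi=\sqrt{K\log B}$. By (\ref{Plow}), for almost all $t$ and for each sign there is a $u\in[H/3,2H/3]$ with
\begin{equation*}
\pm\int_{t+u}^{t+u+h}S(v)\,dv\geq h\sqrt K\gg\frac{\sqrt K}{\log K}.
\end{equation*}

For the upper bound let $\mu=L/K$, and put
\begin{equation*}
G(t)=\sum_{n\geq2}\frac{\Lambda(n)}{n^{1/2+it}\log^{2}n}\hat\phi\Big(\frac{\log n}{\mu}\Big).
\end{equation*}
Let $t$ satisfy the conclusion of Lemma \ref{LS}, and let $t\leq t_{1}\leq t_{2}\leq t+H$. Translating $[t_{1},t_{2}]$ by $v$ alters the integral of $S$ by $O(K|v|)$ if $|v|\leq H/3$, and by $O(|v|\log(T+|v|))$ in any case. Integrating (\ref{conv}) from $t_{1}$ to $t_{2}$ therefore gives
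\begin{equation*}
\pi\int_{t_{1}}^{t_{2}}S(v)\,dv=\Re\{G(t_{2})-G(t_{1})\}+O(K^{2}/L+1).
\end{equation*}
By hypothesis $K^{2}/L\leq\sqrt K/(\log K)^{2}$. The higher powers of primes and the primes $p\leq K$ contribute $O(\sqrt K/(\log K)^{2})$ to $G$. Lemma \ref{Lup} applies to the other terms with
\begin{equation*}
A=\sum_{p>K}\frac{1}{p\log^{2}p}\ll\frac{1}{(\log K)^{2}}.
\end{equation*}
Hence $G\ll\sqrt K/\log K$ throughout $[t,t+H]$, for almost all $t$. This proves Theorem \ref{T3}. \qed

The quantities estimated in Theorems \ref{T1} and \ref{T3} are non-decreasing in $H$. One may apply these theorems with $K$ running over the integers in the permitted range and its two endpoints, and then add the measures of the exceptional sets. Thus, outside a single set of measure $O(T/(\log\log T)^{2})$, both theorems hold for all permitted $H$ at once.

\section{Improvements}

The constant $\sqrt{1-\kappa}$ in Corollary \ref{C1} is smaller than the constant in (\ref{pred}). In the model, the difference is supplied by the primes with $L/K<\log p<L/\sqrt K$. To use them one would need moments of order about $K$, and hence mean values of Dirichlet polynomials longer than any fixed power of $T$.

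The same obstacle prevents one from letting $h\to0$ in Theorem \ref{T2}. For $S(t)$ itself the upper bound proved here is only the $O(\log H)$ of Lemma \ref{LS}. A bound $(\log H)^{1-\delta}$, on almost all intervals of length $\exp((\log T)^{\kappa})$, would be a natural next step towards (\ref{FGH}).

\end{document}
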